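# Gradient maps of linear systems and the optimal constant in the Milnor–Thom bound

Claude

*Autonomous unpublished manuscript*

## Introduction

Bounding the topology of an algebraic set by the degrees of its equations is a problem with a long history, starting with Bézout and Harnack. After the work of Petrovskii and Oleinik [PO], general answers were given by Milnor [M] and Thom [T]. Milnor proved that the sum of the Betti numbers of a subset of $\mathbb R^n$ defined by equations of degree at most $d$ does not exceed $d(2d-1)^{n-1}$. A grid of $d^n$ points shows that the exponent of $d$ is correct. The question is then to find the best coefficient of $d^n$; see [BLR] and [BR].

For complex algebraic sets, even the exponent is recent. It was obtained by Wan and Zhang [WZ], over an arbitrary algebraically closed field. They also found the best coefficient for complete intersections, and left the asymptotically optimal bound in general as an open problem.

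In this paper we solve the problem over $\mathbb C$, and over $\mathbb R$ for mod $2$ Betti numbers. Theorem 1 says that Bézout's bound $d^n$ holds for the sum of all the Betti numbers of a complex algebraic set, provided that the $k$-th one is divided by $\binom{n-1}{k}$. No assumption is made on the dimension, the singularities or the number of equations. It follows that the best coefficient is the middle binomial coefficient $\binom{n-1}{\lfloor (n-1)/2\rfloor}$. Corollary 3 also gives the answer for each prescribed number of equations.

The method comes from Dimca and Papadima [DP]. They showed that the number of cells needed to build a hypersurface complement from a generic hyperplane section is the degree of a gradient map. We attach a gradient map to a whole linear system of hypersurfaces. The number of cells is then bounded, through the polar degrees of Theorem 4, by intersection numbers on a boundary divisor in the graph of this map. The binomial weights arise from the fact that the gradient of a polynomial is linear in its coefficients.

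## 1. The main results

Let $n,d,r$ be positive integers, and let $V\subsetneq\mathbb C^n$ be the common zero set of $r$ polynomials of degree at most $d$. Fix a coefficient field $K$, and write
$$b_k(V)=\dim H^k(V,K),\qquad b(V)=\sum_k b_k(V),\qquad b_c(V)=\sum_k\dim H^k_c(V,K).$$
Since $V$ is affine, $b_k(V)=0$ for $k\ge n$. Set
$$M(n,r)=\max_{1\le j\le \min(n,r)}\binom{n-1}{j-1}.$$

**Theorem 1.** *For any such $V$ and any field $K$, the following hold.*

(i) $\displaystyle\sum_{k=0}^{n-1} b_k(V)\Big/\binom{n-1}{k}\ \le\ d^n.$

(ii) *Both $b(V)$ and $b_c(V)$ are at most $M(n,r)\,d^n$.*

For finite $V$, Part (i) is Bézout's inequality. In general it has the shape of the LYM inequality for antichains [Lu], and Part (ii) plays the role of Sperner's theorem.

Let us compare with the earlier estimates. Regarding $V$ as a real algebraic set gives $b(V)\le d(2d-1)^{2n-1}$; see [M]. Katz [K] proved that $b_c(V)\le 6\cdot 2^r(rd+3)^{n+1}$. The general bound of Wan and Zhang [WZ] is
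$$b_c(V)\le 3^r\binom{n+r-1}{r-1}(d+1)^n,$$
and they lower it to $\binom{n-1}{r-1}(d+1)^n$ when $\dim V=n-r$. For projective hypersurfaces, see also [MPT]. The results of [K] and [WZ] are valid in every characteristic. Our proof needs characteristic zero; see Remark 15.

**Corollary 2.** *If $X\subset\mathbb R^n$ is defined by $r$ real polynomials of degree at most $d$, then*
$$\sum_k\dim H^k(X,\mathbb F_2)\le M(n,r)\,d^n\le\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n .$$

The leading coefficient in Milnor's bound is $2^{n-1}$. Thus $4$ is replaced by $2$ in $\mathbb R^3$, and $8$ by $3$ in $\mathbb R^4$. The new bound is the smaller one whenever $d\ge n\ge 3$, while Milnor's may be smaller when $d$ is small compared to $n$. For large $d$, no further improvement of the coefficient is possible.

**Corollary 3.** *Let $B(n,r,d)$ be the largest value of $b(V)$, for $V$ as in Theorem 1. Then*
$$\lim_{d\to\infty}B(n,r,d)/d^n=M(n,r).$$
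*The same limit is obtained for $b_c(V)$, for the total Betti number of subsets of $\mathbb P^n(\mathbb C)$ defined by $r$ forms of degree at most $d$, and for the total mod $2$ Betti number of the real sets in Corollary 2.*

We deduce Theorem 1 from an inequality for polar degrees. For an irreducible closed subvariety $Z\subsetneq\mathbb C^n$, let $T^*_Z\subset\mathbb C^n\times(\mathbb C^n)^*$ be its conormal variety. Let $N_Z\subset \mathbb C^n\times\mathbb P^{n-1}$ be the projectivization, which has dimension $n-1$. Denote by $h$ and $h'$ the two hyperplane classes of $\mathbb P^n\times\mathbb P^{n-1}$, and put
$$\delta_i(Z)=\int_{\overline{N}_Z}h^i\,(h')^{n-1-i},\qquad \Delta(Z)=\sum_{i=0}^{n-1}\binom{n-1}{i}\delta_i(Z).$$
In other words, $\Delta(Z)$ is the degree of $\overline N_Z$ in the Segre embedding.

A perverse sheaf $P$ on $\mathbb C^n$ has a characteristic cycle $CC(P)=\sum_Z m_Z(P)[T^*_Z]$. If the support of $P$ is a proper subset of $\mathbb C^n$, set
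$$\delta_i(P)=\sum_Z m_Z(P)\,\delta_i(Z),\qquad \Delta(P)=\sum_Z m_Z(P)\,\Delta(Z).$$
For a locally closed set $S\subset\mathbb C^n$, let $K_S$ be the constant sheaf on $S$, extended by zero. We are interested in the perverse cohomology sheaves
$$B_j={}^pH^{\,n-j}(K_V).$$

**Theorem 4.** *One has $B_j=0$ unless $1\le j\le\min(n,r)$, and*
$$\sum_{j=1}^{\min(n,r)}\Delta(B_j)\Big/\binom{n-1}{j-1}\ \le\ d^n .$$

Equality holds for generic complete intersections of every degree and codimension; see Example 14. Estimating each $B_j$ separately could therefore give at best the sum of the binomial coefficients, which is Milnor's $2^{n-1}$ for $r\geq n$. The point of Theorem 4 is that a single bound $d^n$ controls all the codimensions together.

There is also a consequence in commutative algebra, to be compared with the length estimates in [KMSZ].

**Corollary 5.** *Let $I\subset S=\mathbb C[x_1,\dots,x_n]$ be a nonzero ideal generated in degrees at most $d$. The lengths of its local cohomology modules over the Weyl algebra satisfy*
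$$\sum_{j=1}^n \operatorname{length}H^j_I(S)\Big/\binom{n-1}{j-1}\ \le\ d^n.$$

## 2. Polar degrees and affine Lefschetz theory

All sheaves are algebraically constructible; our references are [BBD] and [D]. For a perverse sheaf $P$, the integers $m_Z(P)$ are nonnegative, additive in exact sequences, and unchanged by Verdier duality. They depend only on the stalkwise Euler characteristic of $P$, which equals $\sum_Z(-1)^{\dim Z}m_Z(P)\,\mathrm{Eu}_Z$. Here $\mathrm{Eu}_Z$ is the local Euler obstruction.

We will use three further standard facts.

**(F1)** *Transversality* [Kl]. Let $S\to O$ be a morphism from an irreducible complex variety to a homogeneous space of a connected algebraic group. Let $O'\subset O$ have pure codimension $c$. Then the inverse image of a generic translate of $O'$ is empty or has pure dimension $\dim S-c$. If $S$ and $O'$ are smooth, the morphism is transversal to this translate.

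**(F2)** *Bézout's inequality* [F, §12.2]. On a projective variety, cut an effective $m$-cycle by the zero loci of $q$ sections of globally generated line bundles. Let $\alpha$ be the sum of the $(m-q)$-dimensional components of the intersection, with their intersection multiplicities. Then the full intersection class is the sum of $\alpha$ and an effective class.

**(F3)** *The affine class formula* [STV]; see also [MRWW]. For a generic affine hyperplane $H$, the number $(-1)^{\dim Z}\chi(\mathbb C^n\setminus H,\mathrm{Eu}_Z)$ equals the number of critical points of a generic linear form on $Z_{\rm reg}$. This number is $\delta_0(Z)$.

The next lemma is a sheaf version of the Lefschetz induction used in [DP] and [H]. Local inequalities of the same kind are due to Massey [Ma].

**Lemma 6.** *Let $P$ be a perverse sheaf supported on a proper closed subset of $\mathbb C^n$. For $0\le i\le n-1$, the spaces $H^{-i}(\mathbb C^n,P)$ and $H^{i}_c(\mathbb C^n,P)$ have dimension at most $\delta_i(P)$. For all other $i$ they vanish.*

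*Proof.* By duality, it suffices to treat ordinary cohomology. This vanishes in positive degrees by Artin's theorem.

Let $H$ be a generic affine hyperplane, so that $P_H=P|_H[-1]$ is perverse. We recall from [Bei] why $H^q(\mathbb C^n,H;P)=0$ for $q\ne0$. For $q>0$, apply Artin's theorem to $P$ and $P_H$. For $q<0$, let $\iota:\mathbb C^n\to\mathbb P^n$ be the inclusion. By transversality, the group in question is $H^q_c(\mathbb P^n\setminus\overline H,R\iota_*P)$. It vanishes because $R\iota_*P$ is perverse and $\mathbb P^n\setminus\overline H$ is affine.

By (F3), the remaining group $H^0(\mathbb C^n,H;P)$ has dimension $\delta_0(P)$. The exact sequence of the pair now gives
$$\dim H^0(\mathbb C^n,P)\le\delta_0(P),\qquad H^{-i}(\mathbb C^n,P)\hookrightarrow H^{-i+1}(H,P_H)\quad(i>0).$$
Iterating, we get the vanishing for $i\ge n$, since a generic point misses the support. For $i\le n-1$, we embed $H^{-i}(\mathbb C^n,P)$ in $H^0(\Lambda,P|_\Lambda[-i])$, where $\Lambda$ is a generic affine subspace of codimension $i$. The characteristic cycle of $P|_\Lambda[-i]$ is $\sum m_Z(P)[T^*_{Z\cap\Lambda}\Lambda]$. Hence
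$$\dim H^{-i}(\mathbb C^n,P)\le\sum_Z m_Z(P)\,\delta_0(Z\cap\Lambda).$$

The critical points of a generic linear form $\ell$ on $Z_{\rm reg}\cap\Lambda$ give isolated points of the intersection of $N_Z$ with $\Lambda\times\mathbb P(\Lambda^\perp+\mathbb C\ell)$. So $\delta_0(Z\cap\Lambda)\le\delta_i(Z)$, by (F2). $\square$

Let $E$ be the vector space spanned by the equations of $V$. Since $M(n,r)$ is nondecreasing in $r$, we assume from now on that $r=\dim E$. Put $U=\mathbb C^n\setminus V$.

As in the Stückrad–Vogel procedure [SV], we use generic equations one at a time. Choose a generic basis $f_1,\dots,f_r$ of $E$, let $E_j$ be the span of $f_1,\dots,f_j$, and set
$$U_j=\{f_1=\dots=f_{j-1}=0,\ f_j\ne0\},\qquad A_j=K_{U_j}[n-j+1].$$
The system $E$ has no base points on $U$. By Bertini's theorem, $df_1,\dots,df_{j-1}$ are independent along $U_j$. Thus $U_j$ is empty or smooth of dimension $n-j+1$. Its inclusion in $\mathbb C^n$ is affine, so $A_j$ is perverse.

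**Lemma 7.** *The sheaf $B_j$ vanishes unless $1\le j\le\min(n,r)$, and in this range it is a subquotient of $A_j$. In particular, $m_Z(B_j)\le m_Z(A_j)$ for all $Z$.*

*Proof.* The perverse cohomology of the sheaf $K_V$ lies in degrees between $0$ and $\dim V\le n-1$. So we may assume $1\le j\le n$. The sequence $0\to K_U\to K_{\mathbb C^n}\to K_V\to0$ then embeds $B_j$ in ${}^pH^{n-j+1}(K_U)$.

The sets $U_1\cup\dots\cup U_i$ are open, and the last one is $U$. Hence $K_U$ has a filtration with quotients $K_{U_1},\dots,K_{U_r}$. The $i$-th quotient has a single perverse cohomology sheaf, namely $A_i$, in degree $n-i+1$. Therefore ${}^pH^{n-j+1}(K_U)$ is a subquotient of $A_j$ if $j\le r$, and is zero otherwise. $\square$

Gradient maps enter through the following result. Let $[s:\xi]$, with $s\in\mathbb C$ and $\xi\in(\mathbb C^n)^*$, be coordinates on a projective space $\check{\mathbb P}^n$. We regard each $N_Z$ as a subvariety of the divisor $\{s=0\}$ in $\mathbb C^n\times\check{\mathbb P}^n$. Let $X_j\subset \mathbb C^n\times\check{\mathbb P}^n$ be the closure of
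$$X_j^\circ=\{(x,[t(x):d_xt])\mid x\in U_j,\ t\in E_j,\ t(x)\ne0\}.$$

**Proposition 8** (Ginzburg). *For $Z\ne\mathbb C^n$, the coefficient of $N_Z$ in the cycle $\{s=0\}\cdot[X_j]$ is $m_Z(A_j)$.*

Indeed, [G, Th. 3.2] computes the characteristic cycle of the direct image across a hypersurface $\{f=0\}$. It is the specialization at $s=0$ of the original cycle translated by $s\,d\log f$. By duality, the same holds for extension by zero. In our case the translated cycles are $T^*_{U_j}+s\,d\log f_j$, for $s\neq0$, and their union is the cone over $X_j^\circ$. The statement involves only constructible functions, so it holds for every $K$.

Note that $X_1$ is the graph of the map $[f_1:df_1]$. In this case Proposition 8 and (F3) amount to an affine form of Theorem 1 in [DP].

## 3. The gradient map of a linear system

Projective spaces are spaces of lines. For $x\in\mathbb C^n$, let $e_x\in E^*$ be evaluation at $x$, so that $\langle t,e_x\rangle=t(x)$. We have $e_x\ne0$ exactly when $x\in U$. Define the *gradient map of $E$* by
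$$\gamma:U\times\mathbb P(E)\to\mathbb P^N,\qquad \gamma(x,[t])=[\,t\otimes e_x\ :\ (1,x)\otimes d_xt\,].$$
If $t=\sum t_af_a$, its components are
$$t_af_b(x),\qquad \frac{\partial t}{\partial x_l}(x),\qquad x_i\frac{\partial t}{\partial x_l}(x).$$
All of them are linear in $t$ and have degree at most $d$ in $x$.

Let $G$ be the closure of the set of points $(x,[t],[e_x],\gamma(x,[t]))$ in
$$\mathbb P^n\times\mathbb P(E)\times\mathbb P(E^*)\times\mathbb P^N.$$
It is an irreducible projective variety of dimension $n+r-1$, and its part over $U$ is $U\times\mathbb P(E)$. Denote by $\tau,\lambda,\eta$ the pull-backs of the hyperplane bundles of the last three factors, written additively.

The products $t_af_b$ may be viewed as sections of $\tau+\lambda$, which they generate, and also as sections of $\eta$. The two collections are proportional. Hence the second is the first multiplied by a regular section $\sigma$ of $\eta-\tau-\lambda$. This section has no zeros over $U$. Its divisor $R$ is an effective Cartier divisor, and
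$$\eta=\tau+\lambda+R.\tag{1}$$

Consider the following nonnegative intersection numbers on $G$:
$$
\begin{aligned}
u_j&=\eta^{n}\,\lambda^j\,\tau^{r-1-j} &&(0\le j\le r-1),\\
w_j&=\eta^{n-1}\,\lambda^j\,\tau^{r-j} &&(0\le j\le r),\\
\rho_j&=R\,\eta^{n-1}\,\lambda^{j-1}\,\tau^{r-j}&&(1\le j\le r).
\end{aligned}
$$
Since $\tau^r=0$, we have $w_0=0$. The number $u_0$ is the top projective degree of the rational map $\gamma(\cdot,[t])$ on $\mathbb P^n$, for generic $t$. From Bézout's theorem and (1) we obtain
$$u_0\le d^n,\qquad u_{j-1}=w_{j-1}+w_j+\rho_j.\tag{2}$$

One more relation is needed. It rests on a classical property of multiplication by linear forms, whose proof we include.

**Lemma 9.** *Let $F$ be a complex vector space, and let $W$ be a finite-dimensional subspace of $F\otimes\mathbb C[t_0,\dots,t_j]_m$, where the subscript denotes forms of degree $m$. Then*
$$\dim(t_0W+\dots+t_jW)\ge\frac{m+j+1}{m+1}\dim W.$$

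*Proof.* We may assume that $F$ is finite-dimensional. Choose a basis of $F$ and a monomial order on $F\otimes\mathbb C[t_0,\dots,t_j]$. The dimension of a subspace is the number of its leading monomials.

If $v\otimes t^a$ is a leading monomial of $W$, then each $v\otimes t^at_i$ is a leading monomial of $\sum t_iW$. Give this pair the weight $a_i+1$. The pairs starting at a given monomial have total weight $m+j+1$. Those ending at a given monomial $v\otimes t^b$ have total weight at most $\sum b_i=m+1$. Counting the total weight in both ways proves the claim. $\square$

**Lemma 10.** *For $1\le j\le\min(n,r)-1$, one has $j\,u_j\le n\,w_j$.*

This is close in spirit to the reverse Khovanskii–Teissier inequality and its proof in [JL].

*Proof.* Represent $\lambda^j\tau^{r-1-j}$ by generic, independently chosen linear subspaces of $\mathbb P(E^*)$ and $\mathbb P(E)$. By (F1), we get an effective $n$-cycle, all of whose components meet $U\times\mathbb P(E)$. Each component $Y$ is therefore the closure of a product $Y^\circ\times\mathbb P^j$, where $Y^\circ\subset U$ and $\mathbb P^j\subset\mathbb P(E)$ is linear. It suffices to prove that
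$$j\int_Y\eta^n\le n\int_Y\eta^{n-1}\tau.\tag{3}$$

On $Y^\circ\times\mathbb P^j$, the section $\sigma$ identifies $\eta$ with $\tau$. Restriction thus gives embeddings
$$H^0(Y,m\eta+m'\tau)\subset\mathcal O(Y^\circ)\otimes\mathbb C[t_0,\dots,t_j]_{m+m'},$$
compatible with multiplication by the sections $t_i$ of $\tau$. Applying Lemma 9 repeatedly, we find
$$h^0(Y,m\eta+m'\tau)\ \ge\ h^0(Y,m\eta)\cdot\binom{m+m'+j}{j}\Big/\binom{m+j}{j}.$$

Take $m'=\varepsilon m$, with $\varepsilon>0$ rational, and let $m$ tend to infinity. Since $\eta$ and $\tau$ are nef, asymptotic Riemann–Roch [La, Cor. 1.4.41] yields
$$\int_Y(\eta+\varepsilon\tau)^n\ge(1+\varepsilon)^j\int_Y\eta^n .$$
The two sides agree at $\varepsilon=0$. Comparing their linear terms gives (3). $\square$

**Proposition 11.** $\displaystyle\sum_{j=1}^{\min(n,r)}\rho_j\Big/\binom{n-1}{j-1}\le d^n.$

*Proof.* By (2), $w_1+\rho_1\le d^n$. For $1\le j\le\min(n,r)-1$, formula (2) and Lemma 10 give
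$$w_{j+1}+\rho_{j+1}=u_j-w_j\le\frac{n-j}{j}\,w_j .$$
Equivalently,
$$(w_{j+1}+\rho_{j+1})\Big/\binom{n-1}{j}\ \le\ w_j\Big/\binom{n-1}{j-1}.$$
Add these inequalities to the first one, and discard the last $w$, which is nonnegative. $\square$

## 4. Fixed components of characteristic cycles

The cycle $CC(A_j)$ usually has components which move with the flag $E_1\subset\dots\subset E_r$. The components of $CC(B_j)$ depend only on $V$. In this section we show that the divisor $R$ accounts for all the components over $V$ which do not move.

The group $GL(E)$ acts transitively on each of the two subsets
$$O=\{\langle t,e\rangle\ne0\},\qquad J=\{\langle t,e\rangle=0\}$$
of $\mathbb P(E)\times\mathbb P(E^*)$. The set $J$ is empty for $r=1$. Otherwise it is a contact manifold of dimension $2r-3$, with contact form $\langle t,de\rangle$. In particular, a map to $J$ which pulls this form back to zero has rank at most $r-2$.

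Let $\Omega\subset\mathbb C^n\times\check{\mathbb P}^n\times\mathbb P(E)\times\mathbb P(E^*)$ be the closure of the set of points
$$(x,[t(x):d_xt],[t],[e_x]),\qquad t(x)\ne0.$$
The projection $\nu:\Omega\to\mathbb C^n\times\check{\mathbb P}^n$ is proper. Let $\Omega^\circ$ be the part of $\Omega$ over $O$.

Over $\mathbb C^n\times O$, the formula
$$[s:\xi]\longmapsto\Big[\,s\,\frac{t\otimes e}{\langle t,e\rangle}\ :\ (1,x)\otimes\xi\,\Big]\tag{4}$$
defines a family of linear embeddings $\check{\mathbb P}^n\to\mathbb P^N$. For $e=e_x$, it sends $[t(x):d_xt]$ to $\gamma(x,[t])$. Hence it identifies $\Omega^\circ$ with the open part of $G$ over $\mathbb C^n\times O$. Under this identification $\sigma=s/\langle t,e\rangle$, so that
$$R|_{\Omega^\circ}=\nu^*\{s=0\}.\tag{5}$$

The next lemma controls the rest of $\Omega$.

**Lemma 12.** *Let $Z\subset V$ be irreducible and closed. Let $S\subset\Omega$ be an irreducible closed subvariety lying over $J$, with $\nu(S)=N_Z$. Then $\dim S\le n+r-3$.*

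*Proof.* Replace $[s:\xi]$ by a nonzero vector $(s,\xi)$. This gives $\mathbb C^*$-bundles $\widetilde S\subset\widetilde\Omega$ over $S\subset\Omega$, and we have to show that $\dim\widetilde S\le n+r-2$. The variety $\widetilde\Omega$ is birational to $U\times E$, by means of $s=t(x)$ and $\xi=d_xt$. Thus $t$ and $e=e_x$ are vector-valued rational functions on it, and they satisfy
$$\langle t,de\rangle=\langle\xi,dx\rangle.\tag{6}$$
The subvariety $\widetilde S$ lies in $\{s=0\}$ and dominates $T^*_Z$.

Choose a smooth point $z\in Z$ and a quadratic form $g$ on $\mathbb C^n$ which is nondegenerate on $T_zZ$. Put
$$\ell=\xi-d_xg\in(\mathbb C^n)^*,\qquad \varphi=g(x)+\langle\ell,x\rangle .$$
The map $\ell:T^*_Z\to(\mathbb C^n)^*$ has invertible differential at $(z,0)$, so it is generically étale. By (6), along any fiber of $\ell$ in $\widetilde\Omega$ we have
$$d\varphi=\langle t,de\rangle.\tag{7}$$

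Blow up $\widetilde S$ in $\widetilde\Omega$ and resolve the singularities. The resulting smooth variety contains a prime divisor $D$ dominating $\widetilde S$. Let $p$ be a generic point of $D$, and let $\pi$ be a local equation of $D$ at $p$. Write
$$t=\pi^a t',\qquad e=\pi^b e',$$
where $a,b\in\mathbb Z$ and the vectors $t',e'$ are regular and nonzero at $p$. Since $S$ lies over $J$, the function $\langle t',e'\rangle$ vanishes on $D$.

The map $\ell|_D$ is dominant, hence a submersion at $p$. So the germ $F$ at $p$ of the fiber of $\ell$ is smooth and transversal to $D$. Take coordinates $(\pi,y_1,\dots,y_{r-1})$ on $F$. As $\ell|_{T_Z^*}$ is étale at the image of $p$, the pair $(x,\xi)$ is constant on $F\cap D$, and so is $\varphi$. Let $c\ge1$, possibly infinite, be the order of vanishing of $\varphi|_F-\varphi(p)$ along $F\cap D$.

By (7), on $F$ we have
$$\pi\frac{\partial\varphi}{\partial\pi}=\pi^{a+b}\Big(b\,\langle t',e'\rangle+\pi\Big\langle t',\frac{\partial e'}{\partial\pi}\Big\rangle\Big),\qquad
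\frac{\partial\varphi}{\partial y_i}=\pi^{a+b}\Big\langle t',\frac{\partial e'}{\partial y_i}\Big\rangle .$$
In the first equation, the left side has order exactly $c$, and the right side has order at least $a+b+1$. Hence $c>a+b$. In the second equation, the left side has order at least $c$. It follows that $\langle t',\partial e'/\partial y_i\rangle=0$ on $F\cap D$.

The map $F\cap D\to J$ therefore pulls the contact form back to zero, and has rank at most $r-2$. The other coordinates $x,s,\xi$ are constant on $F\cap D$, which has codimension $n$ in $D$. Consequently the dominant map $D\to\widetilde S$ has rank at most $n+r-2$ at its generic point $p$. $\square$

**Proposition 13.** *Let $\mathcal Z$ be a finite set of irreducible closed subvarieties of $V$. If the basis $f_1,\dots,f_r$ is generic with respect to $\mathcal Z$, then*
$$\sum_{Z\in\mathcal Z}m_Z(A_j)\,\Delta(Z)\le\rho_j\qquad\text{for }1\le j\le\min(n,r).$$

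*Proof.* Consider
$$Q_j=\mathbb P(E_j)\times\mathbb P(E_{j-1}^\perp)\subset\mathbb P(E)\times\mathbb P(E^*).$$
It is cut out by $r-j$ hyperplanes from the first factor and $j-1$ from the second. Let $\Omega_j$ be its inverse image in $\Omega$, and put $\Omega_j^\circ=\Omega_j\cap\Omega^\circ$. A change of basis translates $Q_j$ by an element of $GL(E)$. We apply (F1) to the two orbits separately.

*Over $O$.* The variety $Q_j\cap O$ is smooth of codimension $r-1$. Hence $\Omega_j^\circ$ is empty or has pure dimension $n$, its part over $U$ is a transversal intersection, and its part over $V$ has dimension at most $n-1$. In particular, $\Omega_j^\circ$ meets $R$ properly. Its part over $U$ is the dense open set
$$\{(x,[t])\mid x\in U_j,\ t\in E_j,\ t(x)\ne0\}.$$
Since $df_1,\dots,df_{j-1}$ are independent along $U_j$, the map $\nu$ sends this set isomorphically onto $X_j^\circ$.

*Over $J$.* We have
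$$Q_j\cap J=\big(\mathbb P(E_{j-1})\times\mathbb P(E_{j-1}^\perp)\big)\cup\big(\mathbb P(E_j)\times\mathbb P(E_j^\perp)\big).$$
Each nonempty piece has dimension $r-2$, that is, codimension $r-1$ in $J$. Fix $Z\in\mathcal Z$, and let $S$ be a component of $\nu^{-1}(N_Z)\setminus\Omega^\circ$. These components do not depend on the basis. Either $\nu(S)\neq N_Z$, or Lemma 12 and (F1) give $\dim(S\cap\Omega_j)\le n-2$. In both cases $\nu(S\cap\Omega_j)\ne N_Z$. Therefore the closed set
$$C=\nu(\Omega_j\setminus\Omega_j^\circ)$$
contains none of the varieties $N_Z$, for $Z\in\mathcal Z$.

Now let $\alpha=R\cdot[\Omega_j^\circ]$, an effective $(n-1)$-cycle on $\Omega^\circ$. Over the complement of $C$, the map $\nu|_{\Omega_j^\circ}$ is proper and pushes $[\Omega_j^\circ]$ forward to $[X_j]$. By (5) and the projection formula, it pushes $\alpha$ forward to $\{s=0\}\cdot[X_j]$ there. Let $\alpha_Z$ be the part of $\alpha$ formed by the components which dominate $N_Z$. Proposition 8 shows that $\alpha_Z$ has total degree $m_Z(A_j)$ over $N_Z$.

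For $s=0$, formula (4) is the Segre embedding of $(x,[\xi])$. Taking closures in $G$, we obtain
$$\eta^{n-1}\cdot\overline{\alpha}_Z=m_Z(A_j)\,\Delta(Z).$$

On the other hand, intersections with Cartier divisors commute [F, Th. 2.4]. So $\alpha$ is also the cycle obtained on $\Omega^\circ$ by cutting $[R]$ with the $r-1$ hyperplanes which define $Q_j$, and this intersection is proper there. By (F2), the class $R\,\lambda^{j-1}\tau^{r-j}-\overline\alpha$ is effective on $G$. Since $\eta$ is nef,
$$\sum_{Z\in\mathcal Z}\eta^{n-1}\cdot\overline\alpha_Z\ \le\ \eta^{n-1}\cdot\overline\alpha\ \le\ \rho_j.\qquad\square$$

*Proof of Theorem 4.* The vanishing claim is part of Lemma 7. Let $\mathcal Z$ be the set of all $Z$ such that $m_Z(B_j)>0$ for some $j$. It is a finite set of subvarieties of $V$, and it does not depend on a basis of $E$. Choose the basis generic with respect to $\mathcal Z$. Lemma 7 and Proposition 13 give $\Delta(B_j)\le\rho_j$, and Proposition 11 finishes the proof. $\square$

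## 5. Betti numbers of complex and real algebraic sets

*Proof of Theorem 1.* (i) The perverse spectral sequence has terms $H^{-i}(\mathbb C^n,B_j)$ and converges to $H^{n-j-i}(V,K)$. By Lemma 6,
$$b_k(V)\le\sum_{i+j=n-k}\delta_i(B_j).$$
For $i+j=n-k$, we have
$$\binom{n-1}{j-1}=\binom{n-1}{i+k}\le\binom{n-1}{i}\binom{n-1}{k},$$
because every set with $i+k$ elements is the union of one with $i$ elements and one with $k$ elements. Hence
$$\sum_k\frac{b_k(V)}{\binom{n-1}{k}}\ \le\ \sum_{i,j}\frac{\binom{n-1}{i}\,\delta_i(B_j)}{\binom{n-1}{j-1}}\ =\ \sum_j\frac{\Delta(B_j)}{\binom{n-1}{j-1}}\ \le\ d^n,$$
by Theorem 4.

(ii) The same spectral sequence, and its version with compact supports, show that $b(V)$ and $b_c(V)$ are at most
$$\sum_{i,j}\delta_i(B_j)\le\sum_j\Delta(B_j).$$
Only the indices $1\le j\le\min(n,r)$ occur. By Theorem 4, the last sum is at most $M(n,r)\,d^n$. $\square$

*Proof of Corollary 2.* If all the equations are zero, there is nothing to prove. Otherwise $X$ is the fixed set of complex conjugation on a set $V$ as in Theorem 1. Smith's inequality [Br, Ch. III] bounds the total mod $2$ Betti number of $X$ by that of $V$. Apply Theorem 1(ii) with $K=\mathbb F_2$. $\square$

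*Example 14.* Let $V$ be defined by $j\le n$ generic polynomials of degree $d$. Its closure $\overline V\subset\mathbb P^n$ is smooth and transversal to the hyperplane at infinity. The only nonzero sheaf in Theorem 4 is $B_j=K_V[n-j]$.

The projectivized conormal variety is $V\times\mathbb P^{j-1}$. Its Segre embedding is given by forms of bidegree $(d,1)$ without common zeros on $\overline V\times\mathbb P^{j-1}$. Thus
$$\Delta(B_j)=\int_{\mathbb P^n\times\mathbb P^{j-1}}(dh)^j(dh+\tau)^{n-1}=\binom{n-1}{j-1}d^n,$$
and Theorem 4 is an equality.

Moreover, $V$ has the homotopy type of a bouquet of $(n-j)$-spheres. Its Euler characteristic is the coefficient of $h^n$ in $(1+h)^n(dh)^j(1+dh)^{-j}$. It follows that
$$b_{n-j}(V)=\binom{n-1}{j-1}d^n+O(d^{n-1}).$$
So none of the weights in Theorem 1(i) can be replaced by a larger constant.

*Proof of Corollary 3.* In the affine cases, the upper bounds are Theorem 1(ii) and Corollary 2. For a projective set, decompose $\mathbb P^n$ into the affine spaces $\mathbb C^m$, $0\le m\le n$, and use the subadditivity of $b_c$. This bounds the total Betti number by
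$$1+\sum_{m=1}^nM(m,r)\,d^m=M(n,r)\,d^n+O(d^{n-1}).$$

For the lower bounds, choose $j\le\min(n,r)$ with $\binom{n-1}{j-1}=M(n,r)$. Over $\mathbb C$, use the varieties of Example 14 and their projective closures. For these varieties $b_c=b$ by Poincaré duality, and the part at infinity contributes $O(d^{n-1})$.

Over $\mathbb R$, we use the asymptotically maximal complete intersections of Itenberg–Viro and Bertrand; see [Ber]. These are smooth real complete intersections $Y_d\subset\mathbb P^n$ of $j$ hypersurfaces of degree $d$, such that the ratio of the total mod $2$ Betti numbers of $Y_d(\mathbb R)$ and $Y_d(\mathbb C)$ tends to $1$ as $d\to\infty$. The real part of a generic real hyperplane section of $Y_d$ has total Betti number $O(d^{n-1})$. Remove this section, and apply mod $2$ Poincaré duality to the remaining manifold. We obtain real affine sets with total Betti number $(M(n,r)+o(1))\,d^n$. $\square$

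*Proof of Corollary 5.* Take $K=\mathbb C$, and let $V$ be the zero set of $I$. Under the contravariant Riemann–Hilbert correspondence, the regular holonomic module $H^j_I(S)$ corresponds to $B_j$. Every simple factor of $B_j$ contributes at least $1$ to $\Delta(B_j)$. Now apply Theorem 4. $\square$

*Remark 15.* Fix $n,r,d$ and a prime $l$. The compactly supported étale Betti numbers with coefficients in $\mathbb F_l$ are constructible functions on the space of $r$-tuples of polynomials of degree at most $d$ over $\mathbb Z[1/l]$. By Theorem 1(ii), the locus where their sum exceeds $M(n,r)\,d^n$ misses characteristic zero. It therefore lies over finitely many primes, and the bound on $b_c$ holds in all sufficiently large characteristics.

This argument gives no information when the characteristic is fixed and $d$ tends to infinity. The proofs of Proposition 8 and Lemma 12 use characteristic zero, and that case of the problem in [WZ] is not settled here.
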